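\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\bF}{\mathbb F}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm e}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}

\title{The Ramsey Degrees of Even Matroids and Finite Classical Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A \emph{classical space} is a vector space over a finite field with an alternating, quadratic or Hermitian form. We prove that, among the finite classical spaces of any one kind, every space of dimension at least $2$ has infinite Ramsey degree. Thus none of these classes has a precompact Ramsey expansion, and the infinite-dimensional symplectic, orthogonal and unitary groups over finite fields have non-metrizable universal minimal flows. Each of these groups even has a minimal flow whose orbits are all meagre. Our colourings come from $p$-adic lifts of the forms.
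\end{abstract}

\maketitle

\section{Introduction}

The Graham--Leeb--Rothschild theorem \cite{glr} is Ramsey's theorem for vector spaces over a finite field. We ask how much of it survives when the spaces carry a form that embeddings must preserve.

The simplest case can be stated in the language of Bonamy, Kardo\v{s}, Kelly, Nelson and Postle \cite{bkknp}. A \emph{matroid} is a pair $M=(E,G)$, where $G$ is the set of nonzero vectors of a finite binary vector space and $E\subseteq G$. A \emph{flat} is the set of nonzero vectors of a subspace, and each flat $F$ gives an \emph{induced restriction} $M|F=(E\cap F,F)$. The \emph{critical number} $\chi(M)$ is the least codimension of a flat that avoids $E$. If $|E\cap F|$ is even for all flats $F$ of dimension at least $3$, then $M$ is an \emph{even plane matroid}; the set $E$ is then the support of a quadratic form.

These matroids have unbounded critical number, and one with critical number at least $n+4$ contains every $n$-dimensional even plane matroid as an induced restriction \cite[Theorem 4.7]{bkknp}. One might therefore hope that a colouring of a large enough even plane matroid always has a large induced restriction with few colours. The opposite is true.

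\begin{theorem}\label{main1}
For every $r\ge 1$ there is an integer $c$ such that, for every even plane matroid $M=(E,G)$, the set $E$ has an $r$-colouring in which each flat $F$ with $\chi(M|F)\ge c$ contains elements of all $r$ colours.
\end{theorem}

The same happens over every finite field $\bF$. A \emph{classical space} is an $\bF$-vector space with a possibly degenerate form of one of three \emph{kinds}: alternating, quadratic, or (if $|\bF|$ is a square) Hermitian. An \emph{embedding} is an injective linear map that preserves the form, and its image is a \emph{copy} of its domain. Let $\cK$ be the class of finite classical spaces of one kind over $\bF$. Write $H_n\in\cK$ for the orthogonal sum of $n$ hyperbolic planes, and $H_\infty$ for the union of the $H_n$.

The \emph{Ramsey degree} of $A\in\cK$ is the least $t$ with the following property. For all $B\in\cK$ and $r\ge1$ there exists $C\in\cK$ such that, whenever the embeddings of $A$ in $C$ are $r$-coloured, some copy of $B$ in $C$ contains embeddings of at most $t$ colours. If there is no such $t$, the degree is \emph{infinite}. Our main result is the following.

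\begin{theorem}\label{main2}
Let $A\in\cK$ be nonzero. If the kind is alternating and $|\bF|$ is odd, suppose also that $\dim(A)\ge2$. For every $r\ge1$ there is an integer $n$ such that, for every $C\in\cK$, the embeddings of $A$ in $C$ have an $r$-colouring in which each copy of $H_n$ contains embeddings of all $r$ colours. In particular, $A$ has infinite Ramsey degree.
\end{theorem}

The degree is still infinite if we colour copies rather than embeddings. Indeed, if each copy of $A$ receives the set of colours of its embeddings, then every copy of $H_n$ sees at least $r/|\Aut(A)|$ different sets.

A \emph{flow} of a topological group is a nonempty compact Hausdorff space on which the group acts continuously; it is \emph{minimal} if all its orbits are dense. We give automorphism groups the topology of pointwise convergence.

\begin{theorem}\label{main3}
For every finite field and every kind, the isometry group of $H_\infty$ has a metrizable minimal flow in which every orbit is meagre. Its universal minimal flow is not metrizable.
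\end{theorem}

The obstruction cannot be removed by adding structure. Following the correspondence of Kechris, Pestov and Todorcevic \cite{kpt}, call an $\omega$-categorical structure \emph{Ramsey} if its automorphism group is \emph{extremely amenable}, meaning that each of its flows has a fixed point.

\begin{theorem}\label{main4}
Let $p$ be prime and let $d\ge2$. If an $\omega$-categorical structure interprets, possibly with parameters, an $\bF_p$-vector space with a $d$-linear form of infinite rank, then it has no $\omega$-categorical Ramsey expansion.
\end{theorem}

For $d=2$, rank has its usual meaning; the general definition is in Section~\ref{prelim}. Besides $H_\infty$, the theorem applies, for example, to the countably infinite extraspecial group of exponent $p$ for each odd prime $p$.

\subsection*{Ramsey expansions}

A class that lacks the Ramsey property can often be repaired by enriching each of its members in finitely many ways, for instance by ordering it. Such an enrichment is called a \emph{precompact expansion}. Building on \cite{kpt}, Zucker \cite{zucker} proved that the following are equivalent for a Fra\"iss\'e class of finite structures:
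\begin{itemize}
\item every member has finite Ramsey degree;
\item the class has a precompact Ramsey expansion;
\item the automorphism group of the Fra\"iss\'e limit has a metrizable universal minimal flow.
\end{itemize}
These conditions hold for vector spaces without a form \cite{glr,kpt}. It was asked whether they hold whenever the limit is $\omega$-categorical (see \cite{bpt,mnt}), and Evans, Hubi\v{c}ka and Ne\v{s}et\v{r}il \cite{ehn} found counterexamples among the sparse graphs given by Hrushovski's construction.

Classical spaces are far tamer objects. They are among the basic geometries in the theory of smoothly approximable structures \cite{ch}, and by Witt's theorem their isometry groups have dense locally finite subgroups. As far as we know, it has remained open whether they have precompact Ramsey expansions; see \cite{hk} for a survey of problems of this type. The closest result that we know is due to Ivanov and Jaffar \cite{ij}, who showed that finite symplectic spaces do not themselves have the Ramsey property. This leaves open whether the failure is bounded, and Theorem~\ref{main2} shows that it is not.

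Theorem~\ref{main3} gives more than non-metrizability, since a non-metrizable universal minimal flow can still have a comeagre orbit \cite{kw}. Our examples are not homogeneous in a finite relational language, so they do not address the question of \cite{bpt} about such structures.

\subsection*{Even matroids and lifts}

Two ideas in \cite{bkknp} have parallels here. The first is that evenness is a condition on iterated differences: the `twist doubling' lemma \cite[Lemma 3.1]{bkknp} builds an even matroid from its difference in one direction. The second is that a sufficiently nondegenerate even matroid contains everything that this local condition allows.

We work with functions with values in the $p$-adic integers. A \emph{lift} of a form is such a function that reduces to the form modulo $p$, and whose iterated differences are divisible by prescribed powers of $p$. Lifts always exist, and they restrict to subspaces. We show that, on any subspace where the form has large rank, a lift is equidistributed modulo a high power of $p$, subject to its residue modulo $p$. The digits of the lift then serve as colours. In Theorem~\ref{main1}, for instance, we write the quadratic form as a sum of monomials and colour a vector by the binary digits of the \emph{number} of monomials that equal $1$ there.

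Modulo $p^j$, a lift is a non-classical polynomial in the sense of Tao and Ziegler \cite{tz}, and the identity in Lemma~\ref{topform} comes from their work. The digits of a count of this sort appeared earlier in the counterexamples to the classical form of the inverse conjecture for the Gowers norms \cite{gt,lms}. The only deep tool in our colouring argument is the comparison of analytic rank with partition rank, which is Theorem~\ref{prank}.

One case escapes the method, because in odd characteristic a nonzero alternating form is not the polar form of a quadratic form. It is not needed for Theorem~\ref{main3} or~\ref{main4}.

\begin{question}
Does the one-dimensional space have finite Ramsey degree among the alternating spaces over a finite field of odd characteristic?
\end{question}

\section{Preliminaries}\label{prelim}

Throughout, $p$ is a prime, and vector spaces are over $\bF_p$ unless another field is named. We write $\bZ_p$ for the $p$-adic integers and $\nu$ for the $p$-adic valuation, with $\nu(0)=\infty$. For $c\in\bF_p$, let $|c|$ be its representative in $\{0,\dotsc,p-1\}$. For $a$ in $\bZ_p$ or $\bZ/p^j\bZ$, let $\ee_j(a)=\exp(2\pi\sqrt{-1}\,a'/p^j)$, where $a'$ is any integer congruent to $a$ modulo $p^j$. The \emph{density} of a subset $Z$ of a finite space $W$ is $\mu(Z)=|Z|/|W|$, and $\bE$ denotes a uniform average.

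\subsection*{Polynomials}

Let $f$ be a function from a vector space to an abelian group, and put $\Delta_hf(v)=f(v+h)-f(v)$. A \emph{$k$-fold difference} of $f$ is a function $\Delta_{h_1}\dotsm\Delta_{h_k}f$. We say that $f$ has \emph{degree at most $d$} if all its $(d+1)$-fold differences vanish. For a function $\bF_p^n\to\bF_p$, this holds exactly when it is given by a polynomial of total degree at most $d$.

The operators $\Delta_h$ commute, and
\begin{equation}\label{add}
\Delta_{h+h'}=\Delta_h+\Delta_{h'}+\Delta_h\Delta_{h'}.
\end{equation}
Expanding $(1+\Delta_h)^p=1$ gives $\Delta_h^p=-pU_h\Delta_h$, where $U_h$ is an integer polynomial in $\Delta_h$ with constant term $1$. Therefore
\begin{equation}\label{power}
\Delta_h^{k+i(p-1)}=(-p)^iU_h^i\Delta_h^k\qquad\text{for all $k\ge1$ and $i\ge0$.}
\end{equation}

An \emph{$(m,d)$-variety} in a finite space $W$ is the common zero set of at most $m$ functions $W\to\bF_p$ of degree at most $d$.

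\begin{lemma}\label{variety}
Let $Z$ be an $(m,d)$-variety. The indicator function $1_Z$ is an average of functions $\ee_1(R)$ with $R$ of degree at most $d$. If $Z$ is nonempty, then $\mu(Z)\ge p^{-md}$.
\end{lemma}
\begin{proof}
For the first part, let $R$ range over all linear combinations of the defining functions. The second part is Warning's theorem \cite{warning}, which states that if polynomials over $\bF_p$ in $n$ variables have a common zero and their degrees sum to $D$, then they have at least $p^{n-D}$ common zeros.
\end{proof}

The next lemma is well known; we include its short proof.

\begin{lemma}\label{digits}
If $W$ is finite and $f\colon W\to\bZ/p^j\bZ$ has degree at most $D$, then each fibre of $f$ is a $(j,Dp^{j-1})$-variety.
\end{lemma}
\begin{proof}
For $0\le l<j$, let $f_l(v)\in\bF_p$ be the coefficient of $p^l$ in the base-$p$ expansion of $f(v)$. It suffices to show that $f_l$ has degree at most $Dp^l$. By Lucas's theorem, $f_l(v)\equiv\binom{N}{p^l}\pmod p$ for every nonnegative integer $N$ that represents $f(v)$.

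Fix $v,h_1,\dotsc,h_k\in W$, where $k=Dp^l+1$. For $x\in\{0,1\}^k$ we have
\[f\Big(v+\sum_i x_ih_i\Big)=\sum_{S\subseteq\{1,\dotsc,k\},\ |S|\le D}\Big(\prod_{i\in S}x_i\Big)\Big(\prod_{i\in S}\Delta_{h_i}\Big)f(v).\]
Replace each coefficient on the right by a nonnegative integer representing it. The result is an integer $N(x)$, written as a sum of monomials in $x$, with repetitions, each of degree at most $D$. These monomials take values in $\{0,1\}$, so $\binom{N(x)}{p^l}$ is their elementary symmetric function of order $p^l$. This is a polynomial in $x$ of degree less than $k$, so its alternating sum over $\{0,1\}^k$ is zero. Hence $\Delta_{h_1}\dotsm\Delta_{h_k}f_l(v)=0$.
\end{proof}

\subsection*{Bias}

Let $k\ge2$, and let $T\colon W_1\times\dots\times W_k\to\bF_p$ be a multilinear form on finite spaces. Its \emph{bias} is $\bias(T)=\bE\,\ee_1(T)$. Single out any one variable. Averaging over it first shows that $\bias(T)$ is the probability that a random choice of the other variables makes $T$ identically zero in this one.

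It follows that the bias is unchanged by a nonzero scalar multiple, and does not decrease when a variable is restricted to a subspace. A bilinear form of rank $\rho$ has bias $p^{-\rho}$. A multilinear form on an infinite space has \emph{infinite rank} if its restrictions to finite subspaces have arbitrarily small bias.

We use the following theorem of Bhowmick and Lovett \cite{bl}. Polynomial bounds for it were obtained by Janzer \cite{janzer} and Mili\'cevi\'c \cite{mil}.

\begin{theorem}\label{prank}
For every prime $p$, integer $k\ge2$ and real $\gamma>0$, there is an integer $K$ with the following property. Every $k$-linear form on finite $\bF_p$-spaces with bias at least $\gamma$ is a sum of at most $K$ products $fg$, where in each product $f$ is multilinear in a nonempty proper subset of the variables and $g$ is multilinear in the others.
\end{theorem}

Suppose that $d\ge2$ has been specified and that $Q\colon W\to\bF_p$ has degree at most $d$. Each $d$-fold difference of $Q$ is constant, and by (\ref{add}) the map
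\[\partial Q(h_1,\dotsc,h_d)=\Delta_{h_1}\dotsm\Delta_{h_d}Q\]
is $d$-linear. When $W$ is finite, we put $\bias(Q)=\bias(\partial Q)$.

We also need the standard differencing inequality, which follows from $k$ applications of the Cauchy--Schwarz inequality: for $W$ finite and $f\colon W\to\bZ/p^j\bZ$,
\begin{equation}\label{weyl}
\big|\bE_v\,\ee_j(f(v))\big|^{2^k}\le\bE_{v,h_1,\dotsc,h_k}\,\ee_j\big(\Delta_{h_1}\dotsm\Delta_{h_k}f(v)\big).
\end{equation}

\subsection*{Classical spaces}

Let $\bF$ have characteristic $p$. A classical space has an associated form $b$, namely its alternating form, its Hermitian form, or the polar form of its quadratic form $q$. Let $\beta=\Tr_{\bF/\bF_p}\circ\, b$. This is an $\bF_p$-bilinear form with the same radical as $b$.

Explicitly, $H_n$ is $\bF^n\oplus\bF^n$ with the form $x\cdot y'-y\cdot x'$, or $x\cdot y$, or $x\cdot\overline{y'}+y\cdot\overline{x'}$, according to the kind. In each case $\beta$ is nondegenerate on $H_n$. Every $k$-dimensional space in $\cK$ embeds in $H_k$, by a map $x\mapsto(x,Lx)$ for a suitable triangular matrix $L$.

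By Witt's theorem (see \cite{taylor}), an embedding of a subspace of $H_n$ in $H_n$ extends to an isometry of $H_n$, and hence to one of $H_\infty$. Thus $H_\infty$ is the Fra\"iss\'e limit of $\cK$.

\begin{lemma}\label{maps}
Let $A\in\cK$ have dimension $k$, let $n\ge k$, and regard $W=\Hom_{\bF}(A,H_n)$ as an $\bF_p$-space. Take $d=2$.
\begin{enumerate}[(1)]
\item\label{m1} The form-preserving maps in $W$ make up a nonempty $(m,2)$-variety, where $m$ depends only on $k$ and $\bF$.
\item\label{m2} The non-injective maps in $W$ have density at most $|\bF|^{k-2n}$.
\item\label{m3} If $u,w\in A$ are independent over $\bF$, then $\varphi\mapsto\beta(\varphi u,\varphi w)$ has degree at most $2$ and bias at most $p^{-2n}$.
\item\label{m4} If $u\in A$ is nonzero, and $Q\colon H_n\to\bF_p$ has degree at most $2$ and satisfies $\partial Q=\beta$, then $\varphi\mapsto Q(\varphi u)$ has bias at most $p^{-2n}$.
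\end{enumerate}
\end{lemma}
\begin{proof}
A map preserves the form if and only if it preserves $b$ on pairs of basis vectors and, in the quadratic case, preserves $q$ on basis vectors. Each of these conditions amounts to $[\bF:\bF_p]$ equations of degree at most $2$ over $\bF_p$. Since $A$ embeds in $H_n$, we obtain (\ref{m1}). A given nonzero vector lies in the kernel of a random map with probability $|\bF|^{-2n}$, which gives (\ref{m2}).

For (\ref{m3}), the map $\varphi\mapsto(\varphi u,\varphi w)$ is onto $H_n\times H_n$. The polar form of $(x,y)\mapsto\beta(x,y)$ is $\beta(x,y')+\beta(x',y)$, which is nondegenerate, so its pullback to $W$ has rank at least $2n$. The proof of (\ref{m4}) is the same, using the surjection $\varphi\mapsto\varphi u$.
\end{proof}

\section{Lifts}

Let $V$ be a vector space, not necessarily finite. A function $P\colon V\to\bZ_p$ has \emph{level at most $d$} if
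\[\nu\big(\Delta_{h_1}\dotsm\Delta_{h_k}P(v)\big)\ge\frac{k-d}{p-1}\]
for all $k\ge0$ and all $v,h_1,\dotsc,h_k\in V$. Put
\[D_j=d+(j-1)(p-1)\qquad\text{for $j\ge1$.}\]
If $P$ has level at most $d$, then its $D_j$-fold differences are divisible by $p^{j-1}$, and its reduction modulo $p^j$ has degree at most $D_j$.

Given $d$ and a function $Q\colon V\to\bF_p$ of degree at most $d$, a \emph{lift} of $Q$ is a function $P$ of level at most $d$ that reduces to $Q$ modulo $p$. If $\pi\colon W\to V$ is linear, then $P\circ\pi$ is a lift of $Q\circ\pi$. In particular, lifts restrict to subspaces.

\begin{lemma}\label{level}
If $P$ and $P'$ have levels at most $d$ and $d'$, then $P+P'$ has level at most $\max(d,d')$ and $PP'$ has level at most $d+d'$. Constants have level at most $0$. If $x\colon V\to\bF_p$ is linear, then $v\mapsto|x(v)|$ has level at most $1$.
\end{lemma}
\begin{proof}
The statements on sums and constants are clear. We have
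\[\Delta_h(PP')(v)=\Delta_hP(v)\,P'(v+h)+P(v)\,\Delta_hP'(v).\]
So each value of a $k$-fold difference of $PP'$ is a sum of terms, each the product of a value of an $l$-fold difference of $P$ and a value of a $(k-l)$-fold difference of $P'$, for some $l$. Such a term has valuation at least $(k-d-d')/(p-1)$.

For the last statement, let $f(c)=|c|$ on $\bF_p$, and write $\Delta=\Delta_1$. Every difference operator on $\bF_p$ is $\Delta$ times an integer polynomial in $\Delta$. It therefore suffices to show that the values of $\Delta^kf$ have valuation at least $(k-1)/(p-1)$. This is trivial if $k\le1$.

Otherwise write $k=l+i(p-1)$ with $2\le l\le p$ and $i\ge0$. Since $f$ is linear modulo $p$, the values of $\Delta^lf$ are divisible by $p$. By (\ref{power}), the values of $\Delta^kf$ are divisible by $p^{i+1}$, and $i+1\ge(k-1)/(p-1)$.
\end{proof}

\begin{lemma}\label{exists}
If $Q\colon V\to\bF_p$ has degree at most $d$, then the lifts of $Q$ form a nonempty compact subset $\Omega(Q)$ of the product space $\bZ_p^V$.
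\end{lemma}
\begin{proof}
Suppose first that $V$ is finite. Write $Q$ as a sum of terms $c\,x_1\dotsm x_l$, where $c\in\bF_p$, the $x_i$ are linear, and $l\le d$. Replacing each term by $|c|\,|x_1|\dotsm|x_l|$ gives a lift, by Lemma~\ref{level}.

In general, for each finite subspace $W$ of $V$, the functions $V\to\bZ_p$ that restrict to a lift of $Q|W$ form a nonempty closed set. These sets have the finite intersection property, and their intersection is $\Omega(Q)$.
\end{proof}

The point of the definition is that, for every $j$, the highest differences of a lift modulo $p^j$ still determine $\partial Q$.

\begin{lemma}\label{topform}
Let $d\ge2$ and $j\ge1$, let $P$ be a lift of $Q\colon V\to\bF_p$, and let $D=D_j$. There is a $D$-linear form $T$ on $V$ such that
\[\Delta_{h_1}\dotsm\Delta_{h_D}P(v)\equiv p^{j-1}\,|T(h_1,\dotsc,h_D)|\pmod{p^j}\]
for all $v,h_1,\dotsc,h_D\in V$. Moreover, for all $h,w_2,\dotsc,w_d\in V$,
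\begin{equation}\label{diagonal}
T(\underbrace{h,\dotsc,h}_{D-d+1},w_2,\dotsc,w_d)=(-1)^{j-1}\,\partial Q(h,w_2,\dotsc,w_d).
\end{equation}
\end{lemma}
\begin{proof}
The $D$-fold differences of $P$ are divisible by $p^{j-1}$, and they are constant modulo $p^j$ because the $(D+1)$-fold differences vanish modulo $p^j$. This defines $T$. By (\ref{add}), it is additive in each variable, and so is multilinear.

We have $D-d+1=1+(j-1)(p-1)$, so (\ref{power}) gives
\[\Delta_h^{D-d+1}\Delta_{w_2}\dotsm\Delta_{w_d}P=(-p)^{j-1}U_h^{j-1}\Delta_h\Delta_{w_2}\dotsm\Delta_{w_d}P.\]
Modulo $p$, the function $\Delta_h\Delta_{w_2}\dotsm\Delta_{w_d}P$ is the constant $\partial Q(h,w_2,\dotsc,w_d)$. The operator $U_h$ fixes constants, so dividing by $p^{j-1}$ and reducing modulo $p$ gives (\ref{diagonal}).
\end{proof}

\section{Equidistribution}

In this section, $W$ is a finite space, $d\ge2$, the function $Q\colon W\to\bF_p$ has degree at most $d$, and $P$ is a lift of $Q$. None of the constants will depend on $W$, $Q$ or $P$.

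\begin{lemma}\label{uniform}
For all $p$, $d$, $j\ge1$ and $\eta>0$, there exists $\delta>0$ such that, if $\bias(Q)\le\delta$, then
\[\big|\bE_v\,1_Z(v)\,\ee_j(\lambda P(v))\big|\le\eta\]
for every integer $\lambda$ not divisible by $p$, every $m$, and every $(m,D_j-1)$-variety $Z$ in $W$.
\end{lemma}
\begin{proof}
Let $D=D_j$. Let $K$ be given by Theorem~\ref{prank} for $k=D$ and $\gamma=\eta^{2^D}$, and choose $0<\delta<p^{-KD}$. Suppose that the inequality fails for some $\lambda$ and $Z$. We will show that $\bias(Q)>\delta$. Let $T$ be the form given by Lemma~\ref{topform}.

\begin{claim}\label{tbiased}
$\bias(T)\ge\gamma$.
\end{claim}
\begin{proof}[Subproof:]
By Lemma~\ref{variety}, there is a function $R\colon W\to\bF_p$ of degree less than $D$ such that $f=\lambda P+p^{j-1}|R|$ satisfies $|\bE\,\ee_j(f)|>\eta$. The $D$-fold differences of $p^{j-1}|R|$ vanish modulo $p^j$. So (\ref{weyl}), applied with $k=D$ to the reduction of $f$ modulo $p^j$, gives $\eta^{2^D}\le\bias(\lambda T)=\bias(T)$.
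\end{proof}

By \ref{tbiased} and the choice of $K$, we can write $T=\sum_{i=1}^Kf_ig_i$ as in Theorem~\ref{prank}, allowing zero terms. Name the factors so that each $g_i$ involves the last variable and no $f_i$ does.

Substitute $(h,\dotsc,h,w_2,\dotsc,w_d)$ for the variables, as in (\ref{diagonal}). Since $d\ge2$, the last variable is $w_d$, and it is not one of the copies of $h$. Each $f_i$ therefore becomes a polynomial in $(h,w_2,\dotsc,w_{d-1})\in W^{d-1}$. This polynomial has degree less than $D$, and it vanishes at the origin because $f_i$ involves at least one variable.

By Lemma~\ref{variety}, the common zeros of these $K$ polynomials have density at least $p^{-KD}$ in $W^{d-1}$. At each common zero, (\ref{diagonal}) shows that $\partial Q(h,w_2,\dotsc,w_d)=0$ for all $w_d$. Hence $\bias(Q)\ge p^{-KD}>\delta$.
\end{proof}

For $i\ge0$, the \emph{$i$-digit colouring} of $P$ gives $v$ the unique colour $t\in\{0,\dotsc,p^i-1\}$ for which
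\[P(v)\equiv|Q(v)|+pt\pmod{p^{i+1}}.\]
This colouring commutes with pullback along linear maps.

\begin{theorem}\label{maintech}
For all $p$, $d\ge2$, $i\ge0$, $m\ge0$ and $\eps>0$, there exists $\delta>0$ with the following property. If $\bias(Q)\le\delta$ and $Z$ is a nonempty $(m,d)$-variety in $W$, then each colour in the $i$-digit colouring of $P$ is used on a proportion of $Z$ that is within $\eps$ of $p^{-i}$.
\end{theorem}
\begin{proof}
Let $j=i+1$ and $\eta=\eps p^{-md-1}$. Choose $\delta$ so that the conclusion of Lemma~\ref{uniform} holds for $\eta$ and each of $1,\dotsc,j$.

Fix a colour $t$. For $c\in\bF_p$, let $Z_c=Z\cap Q^{-1}(c)$, which is an $(m+1,d)$-variety, and let $a=|c|+pt$. The points of $Z_c$ with colour $t$ are those at which $P\equiv a\pmod{p^j}$, so their density in $W$ is
\[p^{-j}\sum_{\lambda=0}^{p^j-1}\bE_v\,1_{Z_c}(v)\,\ee_j\big(\lambda(P(v)-a)\big).\]
Since $P\equiv a\pmod p$ on $Z_c$, each of the $p$ terms in which $p^{j-1}$ divides $\lambda$ is equal to $\mu(Z_c)$.

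For any other $\lambda$, we can write $\lambda=p^{j-j'}\lambda'$, where $2\le j'\le j$ and $p\nmid\lambda'$. Then $\ee_j(\lambda P)=\ee_{j'}(\lambda'P)$ and $d\le D_{j'}-1$. By Lemma~\ref{uniform}, the corresponding term has absolute value at most $\eta$.

The displayed density is thus within $\eta$ of $p^{-i}\mu(Z_c)$. Summing over $c$, we find that the points of $Z$ with colour $t$ have density within $p\eta$ of $p^{-i}\mu(Z)$. By Lemma~\ref{variety} we have $p\eta\le\eps\mu(Z)$, and the theorem follows.
\end{proof}

\section{The main results}

We begin with the two colouring theorems. Since colours can be merged, we may assume in both that $r$ is a power of $p$.

\begin{proof}[Proof of Theorem~\ref{main1}]
Let $r=2^i$. Take $\delta$ from Theorem~\ref{maintech} with $p=d=2$, $m=1$ and $\eps=2^{-i-1}$. Choose $c\ge1$ with $2^{1-c}\le\delta$.

Let $M=(E,G)$ be an even plane matroid, and let $Q$ be the indicator function of $E$ on $G\cup\{0\}$, with values in $\bF_2$. A $3$-fold difference of $Q$ is zero if its directions are dependent. Otherwise, each of its values is the parity of the number of elements of $E$ in a coset of a $3$-dimensional subspace $S$. Such a coset is either $S$ or the complement of $S$ in a $4$-dimensional subspace, so this number is even. Thus $Q$ has degree at most $2$. Give $E$ the $i$-digit colouring of a lift of $Q$.

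Let $F$ be a flat with $\chi(M|F)\ge c$, let $W=F\cup\{0\}$, and let $\rho$ be the rank of $\partial Q$ on $W$. The function $Q$ is linear on the radical of this form, so it vanishes on a subspace of codimension at most $\rho+1$ in $W$. Hence $\rho\ge c-1$, and $\bias(Q|W)=2^{-\rho}\le\delta$. The set $E\cap F$ is a nonempty $(1,2)$-variety in $W$, so by Theorem~\ref{maintech} it contains every colour.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Let $p$ be the characteristic of $\bF$, let $r=p^i$, and let $k=\dim(A)$. Take $m$ from Lemma~\ref{maps}(\ref{m1}), and take $\delta$ from Theorem~\ref{maintech} with $d=2$ and $\eps=p^{-i}/2$. Choose $n\ge k$ so that
\[p^{-2n}\le\delta\qquad\text{and}\qquad|\bF|^{k-2n}<\tfrac12p^{-i-2m}.\]
Let $C\in\cK$. We define a function $Q\colon\Hom_\bF(A,C)\to\bF_p$ of degree at most $2$, distinguishing two cases.

\textbf{Case 1:} $k\ge2$.

Fix independent vectors $u,w\in A$, and let $Q(\varphi)=\beta(\varphi u,\varphi w)$.

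\textbf{Case 2:} $k=1$.

There is a function $Q_0\colon C\to\bF_p$ of degree at most $2$ with $\partial Q_0=\beta$. In the quadratic case, take $Q_0=\Tr_{\bF/\bF_p}\circ\, q$. In the Hermitian case, take $Q_0(v)=\Tr_{\bF_0/\bF_p}(b(v,v))$, where $\bF_0$ is the subfield fixed by conjugation. In the alternating case we have $p=2$ by hypothesis. Choose an $\bF_2$-basis $(v_s)$ of $C$, with coordinates $x_s$, and take $Q_0=\sum_{s<s'}\beta(v_s,v_{s'})x_sx_{s'}$. Now fix a nonzero $u\in A$, and let $Q(\varphi)=Q_0(\varphi u)$.

In either case, colour the embeddings of $A$ in $C$ using the $i$-digit colouring of a lift of $Q$. Let $B$ be a copy of $H_n$ in $C$, and let $W$ be the subspace $\Hom_\bF(A,B)$ of $\Hom_\bF(A,C)$. By parts (\ref{m3}) and (\ref{m4}) of Lemma~\ref{maps}, we have $\bias(Q|W)\le\delta$.

The form-preserving maps in $W$ make up a nonempty $(m,2)$-variety, whose density is at least $p^{-2m}$ by Lemma~\ref{variety}. By Theorem~\ref{maintech}, those of any given colour have density at least $\tfrac12p^{-i-2m}$ in $W$. By Lemma~\ref{maps}(\ref{m2}) and the choice of $n$, one of them is injective. So $B$ contains an embedding of each colour.
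\end{proof}

For the remaining theorems we use the space of all lifts as a flow. Suppose that a topological group $\Gamma$ acts linearly on a space $V$, that the stabilizer of each vector is open, and that $Q\colon V\to\bF_p$ is $\Gamma$-invariant and has degree at most $d$. The rule $(gP)(v)=P(g^{-1}v)$ defines a continuous action of $\Gamma$ on $\bZ_p^V$ that preserves $\Omega(Q)$. By Lemma~\ref{exists}, the space $\Omega(Q)$ is then a flow of $\Gamma$, and it is metrizable if $V$ is countable.

\begin{proof}[Proof of Theorem~\ref{main3}]
The second assertion follows from Theorem~\ref{main2} and the theorem of Zucker stated in the introduction. We prove the first.

Let $\Gamma$ be the isometry group of $H_\infty$, acting diagonally on $H_\infty\times H_\infty$. Let $Q(x,y)=\beta(x,y)$ and $d=2$. By Zorn's lemma, $\Omega(Q)$ has a minimal subflow $Y$. Fix vectors $u,w\in H_\infty$ that are independent over $\bF$, and for $a\in\bZ_p$ let
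\[Y_a=\{P\in Y\colon P(u,w)=a\}.\]

\begin{claim}\label{nowhere}
Each of the closed sets $Y_a$ has empty interior in $Y$.
\end{claim}
\begin{proof}[Subproof:]
Suppose not. Then there are $P\in Y$, an integer $j\ge1$, and a finite $\bF$-subspace $A$ containing $u$ and $w$, such that $Y_a$ contains every member of $Y$ that agrees with $P$ modulo $p^j$ on $A\times A$.

Let $k=\dim(A)$. Take $n\ge k$ with $A\subseteq H_n$, and let $W=\Hom_\bF(A,H_n)$. Let $Z$ be the set of form-preserving maps $\varphi\in W$ such that
\[P(\varphi x,\varphi y)\equiv P(x,y)\pmod{p^j}\qquad\text{for all $x,y\in A$.}\]
For fixed $x$ and $y$, the left side is a function of $\varphi$ that has degree at most $D_j$ modulo $p^j$. By Lemmas~\ref{digits} and~\ref{maps}(\ref{m1}), the set $Z$ is an $(m',\ell)$-variety, where $m'$ and $\ell$ do not depend on $n$. It contains the inclusion map, so $\mu(Z)\ge p^{-m'\ell}$.

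If $\varphi\in Z$ is injective, then it is the restriction of some $g\in\Gamma$. The function $g^{-1}P$ belongs to $Y$ and agrees with $P$ modulo $p^j$ on $A\times A$, so $P(\varphi u,\varphi w)=a$. Choose $J$, independent of $n$, with $D_J>\ell$. By Lemma~\ref{maps}(\ref{m2}),
\[\big|\bE_{\varphi\in W}\,1_Z(\varphi)\,\ee_J\big(P(\varphi u,\varphi w)\big)\big|\ge p^{-m'\ell}-2|\bF|^{k-2n}.\]

On the other hand, $\varphi\mapsto P(\varphi u,\varphi w)$ is a lift of $\varphi\mapsto\beta(\varphi u,\varphi w)$, whose bias is at most $p^{-2n}$ by Lemma~\ref{maps}(\ref{m3}). By Lemma~\ref{uniform}, the left side of the last inequality tends to $0$ as $n\to\infty$. This is a contradiction.
\end{proof}

Each $P\in Y$ takes only countably many values, and its orbit is contained in the union of the sets $Y_a$ over these values. By \ref{nowhere}, this union is meagre in $Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main4}]
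Let $V$ be the interpreted space and $\tau\colon V^d\to\bF_p$ the form. Suppose that there is an $\omega$-categorical Ramsey expansion, and let $\Gamma$ be the pointwise stabilizer, in its automorphism group, of the finitely many parameters used in the interpretation. An open subgroup of an extremely amenable group is extremely amenable \cite{bpt}, so $\Gamma$ is extremely amenable. It acts linearly on $V$ with open stabilizers and preserves $\tau$. By the Ryll-Nardzewski theorem, it has finitely many orbits on $V^d$, say $t$.

Let $Q$ be $\tau$, regarded as a function of degree at most $d$ on the space $V^d$. The flow $\Omega(Q)$ has a fixed point $P$. This is a $\Gamma$-invariant lift of $Q$, so it takes at most $t$ values.

Choose $i$ with $p^i>t$, and take $\delta$ from Theorem~\ref{maintech} with $m=0$ and $\eps=p^{-i}/2$. Since $\tau$ has infinite rank, there is a finite subspace $W$ of $V$ on which the multilinear form $\tau$ has bias at most $\delta$. If, for each $l$, we restrict the $l$th argument of $\partial Q$ to the $l$th summand of $W^d$, then we recover this form. Restriction does not decrease bias, so $\bias(Q|W^d)\le\delta$.

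Theorem~\ref{maintech}, applied with $Z=W^d$, now shows that the $i$-digit colouring of $P$ uses all $p^i$ colours. So $P$ takes more than $t$ values, a contradiction.
\end{proof}

\end{document}
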